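\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\PP}{\mathbb P}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cI}{\mathcal I}
\newcommand{\cV}{\mathcal V}
\newcommand{\PFA}{\mathsf{PFA}}
\newcommand{\PID}{\mathsf{PID}}
\newcommand{\res}{{\upharpoonright}}
\newcommand{\low}{^{\downarrow}}
\newcommand{\tup}[1]{\langle#1\rangle}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Col}{Col}
\title{The P-Ideal Dichotomy at Uncountable Cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $\kappa$ be regular and uncountable. From two supercompact cardinals above $\kappa$ we force the P-ideal dichotomy for ideals of sets of size $\kappa$, on underlying sets of arbitrary size. The dichotomy follows from a Ramsey-type axiom which lifts Todor\v cevi\'c's side condition method from $\omega_1$ to $\kappa^+$. The same axiom gives the consistency of $\kappa^+\to(\kappa^+,\kappa\cdot2+1)^2$ for a measurable $\kappa$.
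\end{abstract}
\maketitle

\section{Introduction}
Many applications of the Proper Forcing Axiom pass through a few combinatorial dichotomies. The P-ideal dichotomy of Abraham and Todor\v cevi\'c \cite{AT,T00} is a leading example. It implies Suslin's Hypothesis, refutes $\square(\lambda)$ for every regular $\lambda>\omega_1$, and implies the Singular Cardinal Hypothesis \cite{Viale}. Another is Todor\v cevi\'c's partition theorem \cite{T83}, which rules out S-spaces and gives $\omega_1\to(\omega_1,\alpha)^2$ for all countable $\alpha$. Both can be proved by forcing with finite conditions and chains of elementary submodels.

It is natural to test a higher analogue of $\PFA$ by asking for these consequences. The obstacle is iteration. Shelah's club guessing and non-uniformisation theorems show that $\omega$ steps of quite harmless-looking forcing can collapse $\kappa^+$ (see \cite{Shelah}). Laver and Shelah \cite{LS} got past this for the specialisation of trees, by starting with a large cardinal in the place of $\kappa^+$. Asper\'o, Cox, Karagila and Weiss \cite{ACKW} proved the consistency of the forcing axiom for $\kappa$-lattice $\kappa$-strongly proper posets. They observed that it has few consequences, and showed that the natural ways to strengthen it are inconsistent.

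We show that the P-ideal dichotomy does lift, with no restriction on the ideal or on the size of its underlying set. Fix a regular $\kappa$, and write $A\subseteq^*B$ for $|A\setminus B|<\kappa$. A \emph{$\kappa$-P-ideal} on $X$ is an ideal $\cI$ with $[X]^{<\kappa}\subseteq\cI\subseteq[X]^{\leq\kappa}$ in which any $\kappa$ members have a $\subseteq^*$-upper bound. A set $Z\subseteq X$ is \emph{orthogonal} to $\cI$ if $|Z\cap A|<\kappa$ for all $A\in\cI$. We let $\PID_\kappa$ state that for every $\kappa$-P-ideal $\cI$ on any set $X$, either
\begin{enumerate}
\item some $Y\subseteq X$ of size $\kappa^+$ satisfies $[Y]^{\kappa}\subseteq\cI$, or
\item $X$ is the union of $\kappa$ sets orthogonal to $\cI$.
\end{enumerate}
The usual dichotomy is $\PID_\omega$. We derive $\PID_\kappa$ from a more general principle, the $\kappa$-Chain Axiom (Definition~\ref{axiom}).

\begin{theorem}\label{main}
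Let $\kappa$ be regular and uncountable, and let $\mu<\theta$ be supercompact cardinals above $\kappa$. There is a $\kappa$-directed closed poset which forces $\kappa^{<\kappa}=\kappa$, $\mu=\kappa^+$, $\theta=\kappa^{++}$, and the $\kappa$-Chain Axiom. In particular it forces $\PID_\kappa$.
\end{theorem}

The axiom also bears on the partition calculus. Erd\H os and Rado proved $\kappa^+\to(\kappa^+,\kappa+1)^2$ from $\kappa^{<\kappa}=\kappa$. The next relation, with $\kappa+2$, fails if $2^\kappa=\kappa^+$ by a theorem of Hajnal. Raghavan and Todor\v cevi\'c \cite{RT} showed that it fails if there is a $\kappa^+$-Suslin tree, and asked when it can hold.

\begin{theorem}\label{partition}
Relative to three supercompact cardinals, it is consistent that $\kappa$ is measurable and $\kappa^+\to(\kappa^+,\kappa\cdot2+1)^2$.
\end{theorem}

We know of no earlier model of either $\PID_\kappa$ or $\kappa^+\to(\kappa^+,\kappa+2)^2$ with $\kappa$ regular and uncountable.

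Our forcing is an iteration with side conditions, in the tradition of Asper\'o--Mota \cite{AM} and Neeman \cite{Neeman}. Models are projected to earlier stages much as virtual models are in \cite{MV}, and our guards are akin to Neeman's decorations. As in Todor\v cevi\'c's method, we must amalgamate a condition with a reflected copy of itself, and as in \cite{LS} we use the largeness of $\mu$ to do so. The difficulty is that infinitely many stages now have to be reconciled. We let each model carry only one point, so that the points of the copy can be treated one at a time. Limits of this process require the models of early stages to be closed under operations coming from later stages, and most of the side condition structure is there to ensure this.

Section~\ref{prelim} states the axiom. The forcing is defined in Section~\ref{def}, and its closure is proved in Section~\ref{limits}. Sections~\ref{above} and~\ref{onepoint} contain the amalgamation argument, and Section~\ref{finish} completes the proof of Theorem~\ref{main}. The last section has further applications and two questions.

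\section{Preliminaries}\label{prelim}
A set is \emph{$\kappa$-closed} if it is closed under sequences of length less than $\kappa$. A poset is \emph{$\kappa$-directed closed} if its directed subsets of size less than $\kappa$ have lower bounds.

\begin{definition}\label{axiom}
Let $\cJ$ be a proper $\kappa^+$-complete ideal on $X$ containing the singletons, and let $R\subseteq X\times X$. The triple $(X,\cJ,R)$ is \emph{rich} if for every $Z\subseteq X$ with $Z\notin\cJ$ there are $Z_0\in[Z]^{\leq\kappa}$ and $J\in\cJ$ such that
\[\forall Y\in[X\setminus J]^{<\kappa}\ \exists z\in Z_0\ \forall y\in Y\ (z\mathrel Ry).\]
The \textbf{$\kappa$-Chain Axiom} states that every rich triple has a \emph{chain}: an injective sequence $\tup{x_\xi\mid\xi<\kappa^+}$ in $X$ with $x_\xi\mathrel Rx_\zeta$ whenever $\xi<\zeta$.
\end{definition}

For $\kappa=\omega$ this is an abstract form of the argument in \cite{T83}.

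\begin{proposition}
The $\kappa$-Chain Axiom implies $\PID_\kappa$.
\end{proposition}
\begin{proof}
Call $O\subseteq X$ small if it is a union of $\kappa$ sets orthogonal to $\cI$, and suppose $X$ is not small. Let $\cJ$ be the ideal on $X\times\cI$ generated by the sets
\[J(O,B)=\{(x,A)\mid x\in O\text{ or }B\not\subseteq^*A\},\qquad O\text{ small},\ B\in\cI.\]
It is proper and $\kappa^+$-complete, and it contains the singletons. Let $(x,A)\mathrel R(x',A')$ mean that $x\in A'$ and $x\neq x'$. If $Z\notin\cJ$, then its projection to $X$ is not orthogonal to $\cI$, so it includes some $B\in\cI$ of size $\kappa$. Then $J(B,B)$ and any $Z_0\in[Z]^\kappa$ projecting onto $B$ witness richness. If $\tup{(x_\xi,A_\xi)\mid\xi<\kappa^+}$ is a chain, then $\{x_\xi\mid\xi<\zeta\}\subseteq A_\zeta$ for all $\zeta$, which gives the first alternative.
\end{proof}

\section{The basic ingredients: models, guards and caps}\label{def}
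Let $\kappa<\mu<\theta$ be as in Theorem~\ref{main}. Fix a Laver function $F$ for $\theta$ (see \cite{Laver}) and a well-order $\lhd$ of $V_\theta$. Using a Laver function for $\mu$, fix $h\colon\mu\to\mu$ such that each $h(\eta)$ is a cardinal $\geq2^{\kappa+|\eta|}$, and for every $\lambda$ some $\lambda$-supercompactness embedding $j$ with critical point $\mu$ has $j(h)(\mu)>\lambda$. A \emph{site} is an inaccessible $\delta\in(\kappa,\mu)$ closed under $h$.

Let $\tup{\lambda_\alpha\mid\alpha<\theta}$ be continuous, with $\lambda_0=\mu$ and $\lambda_{\alpha+1}$ the least inaccessible above $\lambda_\alpha$ and the rank of $F(\alpha)$. Let
\[\cV_\alpha=(V_{\lambda_{\alpha+1}},\in,\lhd,\tup{\lambda_\xi\mid\xi\leq\alpha}).\]
The ordinals below $\theta$ are called \emph{levels}. A level $\alpha$ is \emph{thin} if it is a limit ordinal of cofinality less than $\kappa$, and then $c_\alpha$ is the $\lhd$-least cofinal subset of $\alpha$ of size less than $\kappa$. Otherwise $\alpha$ is \emph{full}, and $c_\alpha=\{\alpha\}$.

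An \emph{$\alpha$-hull} is a $\kappa$-closed $Z\prec\cV_\alpha$ with $\kappa\subseteq Z$ and $|Z|<\mu$. Its \emph{traces} are the sets $Z\cap\cV_{\alpha'}$ for $\alpha'\in Z\cap\alpha$, and they are $\alpha'$-hulls.

The following definitions are made by simultaneous recursion on levels. They produce posets $\PP_\alpha$ for full $\alpha$. If $\alpha>0$ is full and $F(\alpha)$ consists of an ordinal $X$ and $\PP_\alpha$-names which are forced to make it a rich triple, we denote these by $X_\alpha,\dot\cJ_\alpha,\dot R_\alpha$. Otherwise $X_\alpha=\varnothing$.

\begin{definition}\label{model}
An \emph{$\alpha$-model} is an $\alpha$-hull $N$ such that:
\begin{enumerate}
\item $\delta_N=N\cap\mu$ is a site, $N$ is $\delta_N$-closed, and $|N|\leq h(\delta_N)$;
\item each trace $N\cap\cV_{\alpha'}$ is an $\alpha'$-model;
\item if $\alpha$ is full and $D\in N$ is predense in $\PP_\alpha$, then $D\cap N$ is predense below every $p\in\PP_\alpha$ which has all traces of $N$ among its models.
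\end{enumerate}
\end{definition}

Clause (3) builds genericity into the definition, so our task will be to show that models exist.

\begin{definition}
There are four kinds of \emph{atoms} of \emph{level} $\alpha$ and \emph{height} $\eta<\mu$:
\begin{itemize}
\item \emph{models} $(\alpha,\eta,N)$, where $N$ is an $\alpha$-model and $\eta=\delta_N$;
\item \emph{guards} $(\alpha,\eta,Z)$, where $\eta$ is a limit of sites, $\operatorname{cf}(\eta)<\kappa$, and $Z$ is an $\alpha$-hull of size at most $h(\eta)$;
\item \emph{caps} $(\alpha,\eta,Z)$, where $\eta$ is a site, $Z\subseteq\cV_\alpha$ and $|Z|<\eta$;
\item \emph{labels} $(\alpha,\eta,x)$, where $\eta$ is a site and $x\in X_\alpha\cup\{\bot\}$.
\end{itemize}
Each atom is tagged with its kind, and we often identify it with its last coordinate. Models and guards of level $\alpha$ are \emph{$\alpha$-nodes}. Labels other than $\bot$ are \emph{points}. The elements of conditions in $\Col(\kappa,{<}\mu)$ count as atoms of level $-1$, without a height.
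\end{definition}

The \emph{positions} of a set $p$ of atoms are the heights of its models. A pair $(\alpha,\eta)$, with $\eta$ a limit ordinal, is \emph{critical} for $p$ if $p$ has an $\alpha$-node of height less than $\eta$ and, for each $\alpha'\in c_\alpha$, the heights of the $\alpha'$-models of $p$ are unbounded in $\eta$. In that case $C_p(\alpha,\eta)$ is the least $\alpha$-hull which includes all $\alpha$-nodes of $p$ of height less than $\eta$, and all $\alpha'$-models of $p$ of height less than $\eta$ with $\alpha'\in c_\alpha$.

\begin{definition}
A \emph{frame} is a set $p$ of atoms with the following properties.
\begin{itemize}
\item[(F1)] The atoms of level $-1$ form a condition in $\Col(\kappa,{<}\mu)$. There are fewer than $\kappa$ positions and fewer than $\kappa$ points. The height of each atom is a position or a limit of positions, and at most $h(\eta)$ atoms have height $\eta$.
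\item[(F2)] The traces of a model (guard) of $p$ are models (guards) of $p$ of the same height.
\item[(F3)] For each level and height there is at most one model and at most one label. If $N$ is an $\alpha$-model of $p$, then every atom of $p$ of level $\alpha$ and height less than $\delta_N$ belongs to $N$.
\item[(F4)] If $(\alpha,\delta,Z)$ is a cap of $p$, then every $\alpha$-node of $p$ of height at most $\delta$ is a subset of $Z$.
\item[(F5)] If $(\alpha,\delta,x)$ is a point of $p$, then $p$ has an $\alpha$-model $N$ of height $\delta$, and $(\alpha',\delta,\bot)\in p$ for all $\alpha'\in N\cap\alpha$.
\item[(F6)] If $p$ has an $\alpha$-node of height less than $\delta$, and an $\alpha'$-model of height $\delta$ for each $\alpha'\in c_\alpha$, then $p$ has an $\alpha$-model of height $\delta$.
\item[(F7)] If $(\alpha,\eta)$ is critical for $p$, then some $\alpha$-guard of $p$ of height $\eta$ includes $C_p(\alpha,\eta)$.
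\end{itemize}
\end{definition}

By (F1), the nodes of height less than a site $\delta$ have total size less than $\delta$, and $|C_p(\alpha,\eta)|\leq\eta^{<\kappa}\leq h(\eta)$. By (F3), an $\alpha$-model of $p$ includes all $\alpha$-nodes of $p$ of smaller height.

\begin{definition}
The \emph{demands} of a frame at level $\alpha$ are these statements in the forcing language of $\PP_\alpha$.
\begin{itemize}
\item[(D1)] For a point $(\alpha,\delta,x)$, with $N$ as in (F5): $x\notin\dot J$ for all names $\dot J\in N$ such that $\Vdash\dot J\in\dot\cJ_\alpha$.
\item[(D2)] For points $(\alpha,\delta,x)$ and $(\alpha,\delta',y)$ with $\delta<\delta'$: $x\mathrel{\dot R_\alpha}y$.
\end{itemize}
Such a demand is \emph{met} in $p$ if it is forced by a member of $\PP_\alpha$ included in $p$. For $\gamma$ full or $\gamma=\theta$, $\PP_\gamma$ consists of the frames with levels below $\gamma$ all of whose demands are met, ordered by $\supseteq$. We let $\PP=\PP_\theta$.
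\end{definition}

We write $p\res\alpha$ for the set of atoms in $p$ of level less than $\alpha$. Note that $\PP_0=\Col(\kappa,{<}\mu)$, that $\PP_\alpha\in\cV_\alpha$, and that frames have size less than $\mu$.

\begin{lemma}\label{cofinal}
Suppose $p$ satisfies (F1)--(F3) and $\alpha$ is thin. Replacing $c_\alpha$ by a cofinal subset does not change the hypothesis of (F6), the critical pairs $(\alpha,\eta)$, or the sets $C_p(\alpha,\eta)$.
\end{lemma}
\begin{proof}
Let $Z$ be an $\alpha$-node of height $\eta_0$, so $c_\alpha\subseteq Z$. For $\alpha'\in c_\alpha$, an $\alpha'$-model $N$ of height above $\eta_0$ includes the trace $Z\cap\cV_{\alpha'}$, and hence $c_\alpha\cap\alpha'$. So $N$ has traces at all levels in $c_\alpha\cap\alpha'$, and it includes the models of smaller height at these levels.
\end{proof}

\begin{lemma}\label{complete}
Let $\alpha$ be full and let $p$ be a frame. Then $p\res\alpha$ is a frame, and if $t\supseteq p\res\alpha$ is a frame with levels below $\alpha$, then $t\cup p$ is a frame. The same holds for conditions. Thus $\PP_\alpha$ is a complete suborder of every later $\PP_\gamma$.
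\end{lemma}
\begin{proof}
Only (F6) and (F7) for $t\cup p$ at levels $\beta\geq\alpha$ need comment. As $\alpha$ is full, a final segment of $c_\beta$ avoids the levels below $\alpha$. By Lemma~\ref{cofinal} these clauses then concern only atoms of $p$. Every demand of $t\cup p$ is a demand of $t$ or of $p$.
\end{proof}

\begin{lemma}\label{top}
If $p$ is a condition and $N$ is an $\alpha$-model with $p\res(\alpha+1)\in N$, then adding $N$ and its traces to $p$ gives a condition.
\end{lemma}
\begin{proof}
All positions of $p$ appear at level $0$, so they are below $\delta_N$. There are no new critical pairs or demands. For (F6), if $\beta$ is thin and $c_\beta\subseteq N\cap(\alpha+1)$, then $\beta\in N\cap(\alpha+1)$ since $N$ is $\kappa$-closed.
\end{proof}

\section{Freezing and taking limits}\label{limits}
A cap $(\alpha,\delta,Z)$ is \emph{tight} for $p$ if $Z$ is the union of the $\alpha$-nodes of $p$ of height less than $\delta$. A frame $p$ is \emph{frozen} if, whenever $\delta$ is a position and $p$ has an $\alpha$-node of height less than $\delta$, it has a model or a tight cap of level $\alpha$ and height $\delta$. Adding any of the missing tight caps to a frame gives a frame; for (F3), use the closure of the later models. So every frame has a frozen extension with the same nodes and points.

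A guard of height $\eta$ is \emph{harmless} over $p$ if $\eta$ is a limit of positions of $p$ and either
\begin{itemize}
\item $p$ has no position above $\eta$, or
\item the guard is a subset of a node of $p$ of the same level, whose height is $\eta$ or the least position above $\eta$.
\end{itemize}

\begin{lemma}\label{harmless}
Suppose $p$ satisfies (F1)--(F6). Let $g$ be a set of guards harmless over $p$, closed under traces, with at most $h(\eta)$ members of each height $\eta$. Then $p\cup g$ satisfies (F1)--(F6), and it has the same critical pairs and the same sets $C(\alpha,\eta)$ as $p$.
\end{lemma}
\begin{proof}
A guard $Z\in g$ of height $\eta$ matters only if $p$ has a position $\delta>\eta$. In that case $Z$ is a subset of a node $Z'$ of $p$ of the same level and of height at most $\delta$. A cap or model of this level and of height $\delta$ includes $Z'$. A model therefore has $Z$ as an element, since $|Z|<\delta$. In (F6), either $Z'$ has height less than $\delta$ or it is the required model. Finally, $Z'$ lies below every limit of positions which is above $\eta$.
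\end{proof}

Let $\bar p$ be the result of adding to $p$, for each critical pair $(\alpha,\eta)$, the set $C_p(\alpha,\eta)$ and its traces as guards of height $\eta$.

\begin{lemma}\label{limit}
Let $p$ be the union of a $\subseteq$-directed family of fewer than $\kappa$ frozen frames $p_i$. Then $\bar p$ is a frame, and the members of $\bar p\setminus p$ are harmless over $p$. If the $p_i$ are conditions, so is $\bar p$.
\end{lemma}
\begin{proof}
Clearly $p$ satisfies (F1)--(F5). We use the following observation.
\begin{itemize}
\item[$(*)$] Let $\delta$ be a position of $p_i$ such that $p_i$ has an $\alpha$-node of height less than $\delta$. If $p$ has an $\alpha$-model of height $\delta'\leq\delta$, and $p_i$ has no position in $[\delta',\delta)$, then $p_i$ has an $\alpha$-model of height $\delta$.
\end{itemize}
Otherwise $p_i$ has a tight cap at $(\alpha,\delta)$. It is a union of nodes of height less than $\delta'$, so it has size less than $\delta'$ and cannot include the given model. This contradicts (F4).

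A frame with an $\alpha$-node has $\alpha'$-nodes of the same height for all $\alpha'\in c_\alpha$. So $(*)$ with $\delta'=\delta$ shows that any instance of the hypothesis of (F6) in $p$ already holds in some $p_i$. Thus $p$ satisfies (F6).

Let $(\alpha,\eta)$ be critical for $p$, and consider only those $p_i$ which have an $\alpha$-node of height less than $\eta$. Suppose first that the positions of some $p_i$ are unbounded in $\eta$. By $(*)$, applied at the levels in $c_\alpha$, the pair is critical for $p_i$. Each $\alpha$-node of $p$ below $\eta$ is included in an $\alpha$-model or tight cap of $p_i$ below $\eta$. For $\alpha'\in c_\alpha$, each $\alpha'$-model of $p$ below $\eta$ is included in one of $p_i$. So $C_p(\alpha,\eta)=C_{p_i}(\alpha,\eta)$, which is included in a guard of $p_i$ of height $\eta$.

Suppose next that the positions of each $p_i$ are bounded in $\eta$, and that $p$ has a least position $\delta>\eta$. Choose $p_i$ having this position. By $(*)$, $p_i$ has models of height $\delta$ at all levels in $c_\alpha$. By (F6) it has an $\alpha$-model of height $\delta$, and this model includes $C_p(\alpha,\eta)$.

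In the remaining case $p$ has no position above $\eta$. So $C_p(\alpha,\eta)$ and its traces are always harmless, and Lemma~\ref{harmless} applies. Each demand of $\bar p$ is a demand of some $p_i$.
\end{proof}

\begin{corollary}\label{closed}
The frozen conditions form a dense $\kappa$-directed closed suborder of $\PP$.\qed
\end{corollary}

\section{Looking at conditions from above}\label{above}
Fix a full level $\gamma_0$ and a $\lambda_{\gamma_0+1}$-supercompactness embedding $j\colon V\to W$ with critical point $\mu$ and $j(h)(\mu)>\lambda_{\gamma_0+1}$. For $\alpha\leq\gamma_0$ let $M_\alpha=j[\cV_\alpha]\in W$.

\begin{theorem}\label{exist}
For every $\alpha\leq\gamma_0$, $M_\alpha$ is a $j(\alpha)$-model in $W$. Hence every element of $\cV_\alpha$ belongs to an $\alpha$-model.
\end{theorem}

The second sentence follows from the first by elementarity. The first is proved by induction in this section and the next. Only clause (3) of Definition~\ref{model} is in doubt, and at level $0$ it holds because $\PP_0$ is a complete suborder of $j(\PP_0)$. So let $\gamma\leq\gamma_0$ be full and nonzero, and assume the theorem below $\gamma$.

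The levels in $j[\gamma]$ are \emph{root} levels. An atom of $W$ is \emph{internal} if it is in the range of $j$, and \emph{external} otherwise. For a set $u$ of atoms of $W$, let $\ext(u)$ be the set of its external atoms, and let $u\low=\{a\mid j(a)\in u\}$. Note that $j(r)=j[r]$ for every frame $r$.

A frame $u$ of $W$ with levels below $j(\gamma)$ is \emph{ready} if it has all $M_\alpha$, $\alpha<\gamma$, among its models. By (F3), an atom of a ready frame at a root level is internal exactly when its height is below $\mu$. External atoms at non-root levels may well have heights below $\mu$.

\begin{lemma}\label{split}
Let $u$ be a ready frame.
\begin{enumerate}
\item $u\low$ is a frame.
\item If $r\supseteq u\low$ is a frame with levels below $\gamma$, then $u\cup j(r)$ is a frame.
\item If $\eta<\mu$ is a site and no external atom of $u$ has height in $[\eta,\mu)$, then deleting the atoms with heights in $[\eta,\mu)$ leaves a frame.
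\end{enumerate}
\end{lemma}
\begin{proof}
Clauses (F1)--(F5) are immediate. For (2), recall that $M_\alpha$ contains all internal atoms of level $j(\alpha)$, and includes all internal nodes of that level. For (F6) and (F7) at a pair $(\beta,\eta')$ there are three cases.

If $\beta$ is a root level and $\eta'<\mu$, then $c_\beta$ consists of root levels, and only internal atoms are involved. If $\beta$ is a root level and $\eta'=\mu$, there is nothing to check.

If $\beta$ is not a root level, or if $\eta'>\mu$, then the hypothesis of (F6), criticality, and $C(\beta,\eta')$ are all \emph{determined by the external atoms}. For root $\beta$ this holds because the internal nodes are subsets of the $M_\alpha$. For non-root $\beta$, cofinally many members of $c_\beta$ are non-root, as $j$ is continuous at ordinals of cofinality less than $\kappa$. So Lemma~\ref{cofinal} applies.
\end{proof}

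\begin{lemma}\label{glue}
Let $v$ be the union of an increasing sequence of frozen ready frames, and $r$ the union of an increasing sequence of frozen frames with levels below $\gamma$, both of length less than $\kappa$. Let $\eta<\mu$, and assume:
\begin{enumerate}
\item $v\low\subseteq r$, $v$ has no position in $[\eta,\mu)$, and $v$ and $r$ have the same positions below $\eta$;
\item each guard in $(\bar v)\low\setminus v\low$ whose height is above all positions of $r$ below $\eta$ is a subset of a node of $\bar r$ of the same level and of height $\eta$.
\end{enumerate}
Then $\bar v\cup j(\bar r)$ is a ready frame, and $(\bar v\cup j(\bar r))\low$ differs from $r$ only by guards.
\end{lemma}
\begin{proof}
We check that each guard in $(\bar v)\low\setminus v\low$ is harmless over $\bar r$. If there is a position between its height and $\eta$, this follows from (1) and Lemma~\ref{limit} for $v$. Otherwise it follows from (2). By Lemma~\ref{harmless}, $\bar r\cup(\bar v)\low$ is a frame. Now apply Lemma~\ref{split}(2) to $\bar v$.
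\end{proof}

Along with Theorem~\ref{exist} we prove the following statement.
\begin{itemize}
\item[$(\mathrm R_\gamma)$] If $s\in j(\PP_\gamma)$ is ready and $D\subseteq\PP_\gamma$ is dense open, then there is $r\in D$ such that $s\low\subseteq r$ and $j(r)$ is compatible with $s$.
\end{itemize}
It implies that $M_\gamma$ is a $j(\gamma)$-model.

Call $r\in\PP_\gamma$ a \emph{reduction} of a ready condition $s$ if $s\low\subseteq r$ and $j(r')$ is compatible with $s$ for all $r'\leq r$. By $(\mathrm R_\gamma)$ every ready condition $s$ has a reduction. Indeed, let $D$ consist of those $r$ for which either $j(r)\perp s$, or $j(r')$ is compatible with $s$ for all $r'\leq r$. Extensions of reductions are reductions, and if $s\leq j(t)$ then every reduction of $s$ extends $t$.

The next lemma is the only place where richness is used.

\begin{lemma}\label{small}
Suppose $X_\alpha\neq\varnothing$ and $(\mathrm R_\alpha)$ holds. Let $e$ be a set of atoms of $W$, and let $Y\subseteq j(X_\alpha)$ have size less than $\kappa$. For $z\in X_\alpha$, let $D_z$ be the set of reductions of those ready $s\in j(\PP_\alpha)$ such that
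\[e\subseteq s\quad\text{and}\quad s\Vdash\forall y\in Y\ (j(z)\mathrel{j(\dot R_\alpha)}y).\]
Let $\dot O$ be the canonical $\PP_\alpha$-name for $\{z\in X_\alpha\mid\dot G\cap D_z=\varnothing\}$. Suppose that a ready condition $s_0\supseteq e$ forces $Y\cap j(\dot J)=\varnothing$ whenever $\dot J\in\cV_\alpha$ names a member of $\dot\cJ_\alpha$. Then every reduction of $s_0$ forces $\dot O\in\dot\cJ_\alpha$.
\end{lemma}
\begin{proof}
Otherwise some reduction $t$ of $s_0$ forces that $\dot O\notin\dot\cJ_\alpha$, and that $\{\dot z_i\mid i<\kappa\}\subseteq\dot O$ and $\dot J$ witness richness for $\dot O$. We may take $\dot J\in\cV_\alpha$. By elementarity there are $s_1\leq s_0,j(t)$ and $i<\kappa$ such that $s_1$ forces $j(\dot z_i)$ to be related to all of $Y$. Take a reduction $t_1$ of $s_1$ which decides $\dot z_i=z$. Take $s_2\leq s_1,j(t_1)$ and a reduction $t_2$ of $s_2$. Then $t_2\in D_z$, yet $t_2\leq t_1\leq t$ forces $z\in\dot O$, a contradiction.
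\end{proof}

\section{One point at a time}\label{onepoint}
Fix a large regular $\chi$. Call $H\prec H(\chi)$ \emph{suitable} if it is $\kappa$-closed, $\kappa\subseteq H$, $|H|<\mu$, and $H$ contains $j\res V_{\theta+\omega}$ and the parameters of the construction. For $a\in V_\theta$, the set
\[H[a]=\{f(a)\mid f\in H\text{ is a function on }V_\theta\}\]
is again suitable. Let $\rho(\alpha)<\lambda_{\alpha+1}$ be the least ordinal of cofinality $\kappa$ above $\lambda_\alpha$ and the ranks of $X_\alpha$ and, if it is defined, $\PP_\alpha$.

\begin{lemma}\label{cover}
Let $H$ be suitable, let $\alpha\in H$ be a level, and let $Z\supseteq H\cap\cV_\alpha$ be an $\alpha$-hull. If $a\in Z\cap V_{\rho(\alpha)}$, then $H[a]\cap\cV_\alpha\subseteq Z$.
\end{lemma}
\begin{proof}
A member of $H[a]\cap\cV_\alpha$ is $f(a)$ for some $f\colon V_{\rho(\alpha)}\to\cV_\alpha$ in $H$. Since $\lambda_{\alpha+1}$ is inaccessible, $f\in H\cap\cV_\alpha\subseteq Z$.
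\end{proof}

A demand of a ready frame $u$ is \emph{mixed} if it is an instance of (D2) for an internal point and an external one. We say that $u$ \emph{accepts} an internal point if all mixed demands involving it are met in $u$. Let $S(u)$ be the set of $\alpha<\gamma$ such that $u$ has an external point of level $j(\alpha)$. Then $|S(u)|<\kappa$, and points of $u\low$ at levels outside $S(u)$ are trivially accepted.

\begin{lemma}[Amalgamation Lemma]\label{amal}
Let $u$ be a ready frame with $u\low\in\PP_\gamma$, let $H$ be suitable with $\ext(u)\in H$, and let $\eta_0<\mu$. Assume that:
\begin{enumerate}
\item all demands of $u$ which are not mixed are met;
\item $u$ accepts all internal points of height less than $\eta_0$;
\item for every $\alpha\in H\cap\gamma$, $u\low$ has an $\alpha$-model of height $\eta_0$ which includes $H\cap\cV_\alpha$.
\end{enumerate}
Then $u$ is included in a member of $j(\PP_\gamma)$.
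\end{lemma}

Let us first see that this gives $(\mathrm R_\gamma)$. Given $s$ and $D$, extend $s$ so that $s\in j(D)$, and take a suitable $H\ni s$. We claim that there are $r\in D$ and $\eta_0<\mu$ such that
\begin{itemize}
\item $s\low\subseteq r$,
\item every point of $r$ with level in $S(s)$ and height less than $\eta_0$ is in $s\low$, and
\item (3) holds with $r$ in place of $u\low$.
\end{itemize}
The parameters $s\low$, $S(s)$ and $H\cap V_{\lambda_\gamma}$ have size less than $\mu$, so $j$ moves them pointwise. Hence $s$ and $\mu$ witness the image of this statement under $j$, and the claim follows. By Lemma~\ref{split}(2), $u=s\cup j(r)$ is a frame. It satisfies (1)--(3), so $s$ and $j(r)$ are compatible.

\begin{proof}[Proof of Lemma~\ref{amal}]
By induction, the lemma and $(\mathrm R_\alpha)$ hold at all nonzero full $\alpha<\gamma$. We build an increasing sequence of ready frames $u_k$, starting from $u_0=u$, and an increasing continuous sequence of ordinals $\eta_k<\mu$. The step from $i$ to $i+1$ also produces a level $\alpha_i$, a model $N_i$ and a set $a_i$. Write
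\[r_k=u_k\low,\qquad S_k=S(u_k),\qquad H_k=H[\tup{a_i\mid i<k}].\]
Let $\beta_0=\gamma$, let $\beta_{i+1}=\alpha_i$, and let $\beta_k=\limsup_{i\to k}\alpha_i$ for limit $k$. We maintain the following.
\begin{itemize}
\item[(a)] $r_k\in\PP_\gamma$ and $\ext(u_k)\in H_k$. In particular $S_k\subseteq H_k$.
\item[(b)] The unmixed demands of $u_k$ are met, and $u_k$ accepts all internal points of height less than $\eta_k$.
\item[(c)] If $\alpha\in H_k\cap\gamma$ and $\alpha\leq\beta_k$, then $r_k$ has an $\alpha$-node of height $\eta_k$ which includes $H_k\cap\cV_\alpha$.
\item[(d)] If $k=i+1$, then $\alpha_i\in S_i$, $N_i$ is an $\alpha_i$-model of $r_k$ of height $\eta_k$, $a_i\in V_{\rho(\alpha_i)}$, and $H_k\cap\cV_{\alpha_i}\subseteq N_i$. All points and all external models in $u_k\setminus u_i$ have levels below $j(\alpha_i)$.
\item[(e)] If $k$ is a successor, then $r_k$ is frozen, and so is the frame $v_k$ obtained from $u_k$ by deleting the atoms with heights in $[\eta_k,\mu)$.
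\item[(f)] If $k$ is a limit, then $u_k\setminus\bigcup_{i<k}u_i$ consists of guards.
\end{itemize}
In (e), the heights below $\mu$ of external atoms lie in $H_k\cap\mu\subseteq\eta_k$. So $v_k$ is a frame by Lemma~\ref{split}(3), and $\ext(v_k)=\ext(u_k)$.

\begin{claim}\label{know}
If $\alpha\in S_k$ and $N$ is an $\alpha$-model of $r_k$ of height at least $\eta_k$, then $H_k\cap\cV_\alpha\subseteq N$.
\end{claim}
\begin{proof}
Let $l=\sup\{i+1\mid i<k,\ \alpha_i\geq\alpha\}$. Then $\alpha\leq\beta_l$, and $\alpha\in S_l\subseteq H_l$ by (d) and (f). By (c), $H_l\cap\cV_\alpha\subseteq N$. We show by induction on $i\in[l,k]$ that $H_i\cap\cV_\alpha\subseteq N$. If this holds for some $i<k$, then $\alpha_i\in N\cap\alpha$, so $N_i\subseteq N$ by (F2) and (F3), and so $a_i\in N$. Thus at each stage $i$ the sequence $\tup{a_{i'}\mid l\leq i'<i}$ is in $N\cap V_{\rho(\alpha)}$, and we can apply Lemma~\ref{cover} to $H_l$.
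\end{proof}

\emph{The successor step.} If $r_k$ has no point with level in $S_k$ and height at least $\eta_k$, we stop. Otherwise let $(\alpha,\delta,x)$ be such a point with $\delta$ least, and let $N$ be the $\alpha$-model of height $\delta$. The point is unique: of two candidates, the model of the one at the higher level would contain the lower level by Claim~\ref{know}, contrary to (F5) and (F3).

Let $N^+$ be the $\alpha$-model of $r_k$ of least height $\delta^+>\delta$. If there is none, first add one to $r_k$ and to $u_k$, using Theorem~\ref{exist} at $\alpha$ and Lemmas~\ref{top} and~\ref{split}(2). We have $x\in N^+$ and $H_k\cap\cV_\alpha\subseteq N\subseteq N^+$. Moreover,
\begin{equation}\label{gap}
\text{no point of }r_k\text{ with level in }S_k\setminus\alpha\text{ has height in }(\delta,\delta^+),
\end{equation}
since by Claim~\ref{know} its model would be, or have as a trace, an $\alpha$-model of that height.

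By the choice of $\delta$, the lemma at $\alpha$ applies to $u_k\res j(\alpha)$, $H_k$ and $\delta$, with the traces of $N$ witnessing (3). So there is a condition $s_*\supseteq u_k\res j(\alpha)$ in $j(\PP_\alpha)$. Let $t_*$ be a reduction of $s_*$; then $t_*\leq r_k\res\alpha$.

Apply Lemma~\ref{small} with $e=\ext(u_k\res j(\alpha))$ and with $Y$ the set of external points of $u_k$ at level $j(\alpha)$. The models of these points include $M_\alpha$, so their demands (D1) show that $s_*$ is as required. Hence $t_*\Vdash\dot O\in\dot\cJ_\alpha$. Both $\dot O$ and $\tup{D_z\mid z\in X_\alpha}$ lie in $H_k\cap\cV_\alpha\subseteq N$. The demand (D1) for $x$ now gives $t_*\Vdash x\notin\dot O$. In other words, $D_x$ is predense below $t_*$.

By Definition~\ref{model}(3), if $D\in N^+$ is predense below some $t\leq r_k\res\alpha$ in $\PP_\alpha$, then $t$ is compatible with a member of $D\cap N^+$. Using this, we construct decreasing sequences of ready conditions $s_n\in j(\PP_\alpha)$ and of frozen $t_n\in\PP_\alpha$, for $n<\omega$, such that $t_n$ is a reduction of $s_n$. Each $s_n$ will lie in $H_k[b_n]$ for a finite sequence $b_n\in N^+\cap V_{\rho(\alpha)}$. By Lemma~\ref{cover}, $H_k[b_n]\cap\cV_\alpha\subseteq N^+$.

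Choose $d_0\in D_x\cap N^+$ and a frozen $t_0\leq t_*,d_0$. Let $b_0=\tup{x,d_0}$, and let $s_0\in H_k[b_0]$ witness that $d_0\in D_x$.

Given $s_n$ and $t_n$, let $T_n$ be the set of atoms of $t_n$ with level in $N^+\cap\alpha$ and height less than $\delta^+$. By (F3) for the traces of $N^+$, and by the closure of $N^+$, we have $T_n\in N^+$. Let $D^n$ be the set of reductions of frozen conditions in $j(\PP_\alpha)$ which include $s_n\cup j(T_n)$. Then $D^n\in H_k[\tup{b_n,T_n}]\cap\cV_\alpha\subseteq N^+$. Also $D^n$ is dense below $t_n$: for $t\leq t_n$, take a reduction of a frozen common extension of $s_n$ and $j(t)$. Choose $d_{n+1}\in D^n\cap N^+$ and a frozen $t_{n+1}\leq t_n,d_{n+1}$. Let $b_{n+1}=b_n{}^\frown\tup{T_n,d_{n+1}}$, and let $s_{n+1}\in H_k[b_{n+1}]$ witness that $d_{n+1}\in D^n$.

Put $\alpha_k=\alpha$, $N_k=N^+$, $\eta_{k+1}=\delta^+$ and $a_k=\tup{b_n\mid n<\omega}$. Then $H_{k+1}\cap\cV_\alpha\subseteq N^+$, which gives (c). Let $s=\bigcup_ns_n$ and $t=\bigcup_nt_n$. Then $s$ and $\bar s$ belong to $H_{k+1}$, so $(\bar s)\low$ is an element and a subset of $N^+$. It follows that $s$ has no position in $[\delta^+,\mu)$, and that each guard of $(\bar s)\low$ is included in the trace of $N^+$ at its level. We have $s\low\subseteq t$, and the sets $T_n$ ensure that $s$ and $t$ have the same positions below $\delta^+$. By Lemma~\ref{glue} at $\alpha$, with $\eta=\delta^+$, the set $\bar s\cup j(\bar t)$ is a frame. It includes $u_k\res j(\alpha)$, so
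\[u'=u_k\cup\bar s\cup j(\bar t)\]
is a frame by Lemma~\ref{complete}, and $(u')\low$ is a condition.

We check (b) for $u'$. Below level $j(\alpha)$, all external points are in the condition $\bar s$. So are all internal points of height less than $\delta^+$ at levels in $j[S(u')\cap\alpha]$, because $S(u')\cap\alpha\subseteq N^+$. At the levels from $j(\alpha)$ on there are no new points. By \eqref{gap}, the only point there that newly needs to be accepted is $j(x)$, and $s_0$ meets its mixed demands.

Finally, obtain $u_{k+1}$ from $u'$ by adding all missing tight caps, except those with a non-root level and a height in $[\delta^+,\mu)$. This gives (e). The external caps added are determined by $\ext(u')$ and the positions below $\delta^+$, which can be read off $s$. So $\ext(u_{k+1})\in H_{k+1}$, and (a)--(e) hold.

\medskip
\emph{The limit step.} Let $k<\kappa$ be a limit, and put $\eta=\eta_k$ and $\beta=\beta_k$. Since $\gamma$ is full, $\beta<\gamma$. Let $r=\bigcup_{i<k}r_{i+1}$ and $v=\bigcup_{i<k}v_{i+1}$. Let
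\[l=\sup\{i+1\mid i<k,\ \alpha_i>\beta\}.\]
Then $l<k$ and $\beta\leq\beta_l$. By (d), each $\alpha_i$ with $l\leq i<k$ is bounded by a member of $S_l\cap(\beta+1)$. Hence $\beta=\sup(S_l\cap(\beta+1))\in H_l$.

\begin{claim}\label{guard}
The pair $(\beta,\eta)$ is critical for $r$, and $H_k\cap\cV_\beta\subseteq C_r(\beta,\eta)$.
\end{claim}
\begin{proof}
By (c), $r$ has a $\beta$-node of height $\eta_l$ which includes $H_l\cap\cV_\beta$. Let $\alpha'\in c_\beta$, so $\alpha'\in H_l$. Cofinally many $i\in[l,k)$ have $\alpha_i\geq\alpha'$. For these $i$, $N_i\cap\cV_{\alpha'}$ is an $\alpha'$-model of $r$ of height $\eta_{i+1}$, and it includes $H_{i+1}\cap\cV_{\alpha'}$. So the pair is critical. Each $a_i$ with $l\leq i<k$ lies in $\cV_{\alpha'}$ for some $\alpha'\in c_\beta$, and hence in $C_r(\beta,\eta)$. Now apply Lemma~\ref{cover} to $H_l$.
\end{proof}

Let $Z^*=C_r(\beta,\eta)$. It is a guard of $\bar r$, and together with its traces it will witness (c). We wish to set $u_k=\bar v\cup j(\bar r)$, so we verify Lemma~\ref{glue}(2); clause (1) is clear. The guards in question have height $\eta$, and each comes from a pair $(\beta',\eta)$ critical for $v$. If $\beta'$ is a root level, the guard is already in $\bar r$, since $v\low$ and $r$ agree below height $\eta$.

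Suppose $\beta'$ is not a root level. Then for cofinally many levels in $c_{\beta'}$, external models of that level were added cofinally often below $k$. So $\beta'\leq j(\beta)$ by (d). Let $B$ be the union of all the guards in $(\bar v)\low$ which arise from such pairs. If $B\neq\varnothing$, then $\eta$ is a limit of heights of external atoms, so $\eta\in H_k$. As in the proof of Lemma~\ref{split}, $B$ is determined by $\eta$ and $\ext(v)$, so $B\in H_k$. Also $B\subseteq\cV_\beta$ and $|B|\leq\eta^{<\kappa}$. Thus $H_k\cap\cV_\beta$ contains a map from ${}^{<\kappa}\eta$ onto $B$. Since ${}^{<\kappa}\eta\subseteq Z^*$, Claim~\ref{guard} gives $B\subseteq Z^*$. A guard contains its own level, so each of these guards is included in $Z^*$ or in the trace of $Z^*$ at that level.

Therefore $u_k$ is a frame, (f) holds, and $r_k\in\PP_\gamma$. The new external guards come from pairs with a non-root level or a height above $\mu$. They are thus determined by $\ext(v)\in H_k$, which gives (a). Each demand of $u_k$ is a demand of an earlier $u_i$, and (b) follows.

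\medskip
\emph{Termination.} Suppose the construction runs through all $k<\kappa$. The points treated have strictly increasing heights. By (f), the point treated at a limit stage $k$ belongs to $r_i$ for some $i<k$. By Fodor's lemma a single $r_i$ has $\kappa$ points, contrary to (F1). So we stop at some $k<\kappa$. Then $u_k$ accepts all internal points, all its demands are met, and $u_k\in j(\PP_\gamma)$.
\end{proof}

This completes the proof of Theorem~\ref{exist}. As $\gamma_0$ was arbitrary, models exist at every level.

\section{Getting the Chain Axiom}\label{finish}
\begin{lemma}\label{cardinals}
$\PP$ forces $\kappa^{<\kappa}=\kappa$, $\mu=\kappa^+$ and $\theta=\kappa^{++}$.
\end{lemma}
\begin{proof}
Given conditions $p_\alpha$ for $\alpha<\theta$, Fodor's lemma makes $p_\alpha\res\alpha$ constant on a stationary set of inaccessibles. If $\alpha<\alpha'$ are in this set and $p_\alpha\in\PP_{\alpha'}$, then $p_\alpha$ and $p_{\alpha'}$ are compatible by Lemma~\ref{complete}. So $\PP$ has the $\theta$-c.c.

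A condition $p$ and a name $\dot f$ for a function from $\kappa$ to $\mu$ may therefore be taken to come from some $\PP_\gamma$. Take a $\gamma$-model $N$ containing both, and add it to $p$ by Lemma~\ref{top}. The result forces that $\dot f$ is bounded by $\delta_N$. So $\mu$ remains regular. In view of $\PP_0$ and Corollary~\ref{closed}, $\mu$ becomes $\kappa^+$ and $\kappa^{<\kappa}=\kappa$. By Lemma~\ref{top} again, the $\alpha$-models in the generic filter cover $\cV_\alpha$, so $\lambda_\alpha$ has size $\mu$ in the extension.
\end{proof}

\begin{lemma}\label{chain}
If $X_\alpha\neq\varnothing$, then every $p\in\PP_\alpha$ has an extension in $\PP_{\alpha+1}$ which forces that $(X_\alpha,\dot\cJ_\alpha,\dot R_\alpha)$ has a chain.
\end{lemma}
\begin{proof}
Take an $(\alpha+1)$-model $N$ containing $p$ and $\PP_{\alpha+1}$. Add to $p$ the traces of $N$ and the labels $(\alpha',\delta_N,\bot)$ for $\alpha'\in N\cap\alpha$. The members of $\dot\cJ_\alpha$ with names in $N$ are forced not to cover $X_\alpha$, as $|N|<\mu$. Extend the part of the condition below level $\alpha$ so that it forces some particular $x$ to lie outside all of them. Then add the point $(\alpha,\delta_N,x)$, and call the result $q$.

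By Definition~\ref{model}(3), $q$ forces that if the heights of the generic points of level $\alpha$ are bounded in $\mu$, then they are bounded below $\delta_N$. So $q$ forces that they are unbounded. The points are distinct by (F3) and (D1), and by (D2) they form a chain when ordered by height.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We force with the frozen conditions of $\PP$. Only the Chain Axiom remains to be checked. Suppose that $p$ forces $(X,\dot\cJ,\dot R)$ to be a rich triple with no chain. We may assume that $X$ is an ordinal and that every condition forces richness. Let $\pi\colon V\to V'$ be a sufficiently closed supercompactness embedding with critical point $\theta$ such that $\pi(F)(\theta)=(X,\dot\cJ,\dot R)$.

The construction up to a level $\alpha<\theta$ takes place inside $V_\theta$. So in $V'$, $\PP$ is stage $\theta$ of $\pi(\PP)$, and our triple is the one used at level $\theta$. Let $G'$ be $\pi(\PP)$-generic over $V$, containing the extension of $p$ given by Lemma~\ref{chain} in $V'$, and let $G=G'\cap\PP$. Since $\pi$ fixes $\PP$ pointwise, it lifts to $\pi\colon V[G]\to V'[G']$.

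In $V'[G']$ there is a chain $\tup{x_\xi\mid\xi<\mu}$ for $R$. As $\pi\res X\in V'$, the sequence $\tup{\pi(x_\xi)\mid\xi<\mu}$ lies in $V'[G']$, and it is a chain for $\pi(R)$. By elementarity $R$ has a chain in $V[G]$, contradicting $p\in G$.
\end{proof}

\section{What does the axiom buy?}
Throughout this section $\kappa$ is regular and uncountable. We begin with an example of the reach of $\PID_\kappa$ beyond $\kappa^+$, adapting the argument against square in \cite{T00}.

\begin{corollary}
Assume $\PID_\kappa$ and let $\lambda>\kappa^+$ be regular. Let $d\colon[\lambda]^2\to\kappa$ satisfy
\[d(\xi,\nu)\leq\max\{d(\xi,\zeta),d(\zeta,\nu)\}\quad\text{and}\quad d(\xi,\zeta)\leq\max\{d(\xi,\nu),d(\zeta,\nu)\}\]
for all $\xi<\zeta<\nu$. Then $d$ is bounded on the pairs from some unbounded subset of $\lambda$.
\end{corollary}
\begin{proof}
Put $A\in[\lambda]^{\leq\kappa}$ in $\cI$ if for some (equivalently, every) $\zeta>\sup A$, all the sets $\{\xi\in A\mid d(\xi,\zeta)\leq i\}$, $i<\kappa$, have size less than $\kappa$. Given $A_i\in\cI$ for $i<\kappa$, and $\zeta$ above them all, $\bigcup_i\{\xi\in A_i\mid d(\xi,\zeta)>i\}$ is a $\subseteq^*$-upper bound in $\cI$. The first alternative of $\PID_\kappa$ fails by the pigeonhole principle. So some unbounded $Z$ is orthogonal to $\cI$. Then $d(\cdot,\zeta)$ is bounded on $Z\cap\zeta$ for every $\zeta$, and one bound works for unboundedly many $\zeta\in Z$.
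\end{proof}

For $c\colon[\kappa^+]^2\to2$ and $y<\kappa^+$, let $E_y=\{x<y\mid c(x,y)=1\}$. The next lemma lifts the partition theorem of \cite{T83}.

\begin{lemma}\label{blocks}
Assume the $\kappa$-Chain Axiom, and suppose that $c$ has no $0$-homogeneous set of size $\kappa^+$. Then there is an unbounded $Z\subseteq\kappa^+$ such that for all $A\in[Z]^{\leq\kappa}$ and $\eta<\kappa^+$, some $Y\in[\kappa^+\setminus\eta]^{<\kappa}$ satisfies $A\subseteq\bigcup_{y\in Y}E_y$.
\end{lemma}
\begin{proof}
Let $\cJ$ be the bounded ideal on $\kappa^+$, and let $x\mathrel Ry$ mean that $x<y$ and $c(x,y)=0$. This triple has no chain, so some $Z$ witnesses that it is not rich.
\end{proof}

\begin{corollary}
Assume the $\kappa$-Chain Axiom. Let $T$ be a regular space in which intersections of fewer than $\kappa$ open sets are open. If $T$ has hereditary density at most $\kappa$, then it has hereditary Lindel\"of degree at most $\kappa$.
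\end{corollary}
\begin{proof}
Otherwise there are points $t_\xi$, for $\xi<\kappa^+$, with closed neighbourhoods $U_\xi$ containing no later point. For $\xi<\zeta$ let $c(\xi,\zeta)=1$ if and only if $t_\xi\in U_\zeta$. A $0$-homogeneous set indexes a discrete subspace, so Lemma~\ref{blocks} provides a set $Z$. Choose $A\in[Z]^{\leq\kappa}$ indexing a dense subset of $\{t_\xi\mid\xi\in Z\}$, and let $Y$ cover $A$ as in the lemma. The closed set $\bigcup_{\zeta\in Y}U_\zeta$ then contains $t_\xi$ for all $\xi\in Z$, which is impossible.
\end{proof}

\begin{proposition}\label{meas}
If $\kappa$ is measurable and the $\kappa$-Chain Axiom holds, then $\kappa^+\to(\kappa^+,\kappa\cdot2+1)^2$.
\end{proposition}
\begin{proof}
Suppose that $c$ has no $0$-homogeneous set of size $\kappa^+$. We need the following form of the Erd\H os--Rado argument.
\begin{itemize}
\item[$(\dagger)$] If $X\subseteq\kappa^+$ is unbounded and $f_i\colon X\to V_\kappa$ for $i<\kappa$, then $X$ contains an increasing $1$-homogeneous sequence $\tup{y_i\mid i\leq\kappa}$ with $f_i(y_i)=f_i(y_\kappa)$ for all $i<\kappa$.
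\end{itemize}
To prove it, identify $X$ with $\kappa^+$. For each $\delta$ of cofinality $\kappa$, try to build such a sequence greedily with $y_\kappa=\delta$. Suppose every attempt gets stuck. Then stationarily many $\delta$ get stuck at the same step $i$, with the same sequence and the same value of $f_i(\delta)$. These $\delta$ form a $0$-homogeneous set, since otherwise one of them would continue the sequence of another. This contradiction proves $(\dagger)$.

Let $Z$ be as in Lemma~\ref{blocks}. By $(\dagger)$ it includes a $1$-homogeneous set $A$ of order type $\kappa$. Identify $A$ with $\kappa$ and fix a normal measure $U$ on it. By Lemma~\ref{blocks} and $\kappa$-completeness, the set $X=\{y>\sup A\mid E_y\cap A\in U\}$ is unbounded. Apply $(\dagger)$ to $X$ with $f_i(y)=(E_y\cap A)\cap(i+1)$. As in the proof of Galvin's theorem on normal filters, consider
\[A'=\{\xi\in E_{y_\kappa}\cap A\mid\xi\in E_{y_i}\text{ for all }i<\xi\}\in U.\]
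If $\xi\in A'$ and $\xi\leq i<\kappa$, then $\xi\in f_i(y_\kappa)=f_i(y_i)$. So $A'\subseteq E_{y_i}$ for all $i\leq\kappa$, and $A'\cup\{y_i\mid i\leq\kappa\}$ is $1$-homogeneous of order type $\kappa\cdot2+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{partition}]
Let $\kappa<\mu<\theta$ be supercompact. By Laver's theorem \cite{Laver}, a forcing of size $\kappa$ makes the supercompactness of $\kappa$ indestructible by $\kappa$-directed closed posets. It preserves the supercompactness of $\mu$ and $\theta$. Now apply Theorem~\ref{main} and Proposition~\ref{meas}.
\end{proof}

Without the measure, the argument still gives a $1$-homogeneous set of order type $\kappa$ with two common neighbours above it, but we cannot arrange that the two are joined.

\begin{question}
Is $\omega_2\to(\omega_2,\omega_1+2)^2$ consistent?
\end{question}

We also do not know whether our axiom has the effect on cardinal arithmetic that is sought in \cite{ACKW}.

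\begin{question}
Does the $\kappa$-Chain Axiom imply $2^\kappa\leq\kappa^{++}$?
\end{question}

\begin{thebibliography}{99}
\bibitem{AT} U. Abraham and S. Todor\v cevi\'c, \emph{Partition properties of $\omega_1$ compatible with CH}, Fund. Math. \textbf{152} (1997).
\bibitem{ACKW} D. Asper\'o, S. Cox, A. Karagila, and C. Weiss, \emph{The $\kappa$-strongly proper forcing axiom}, arXiv preprint, 2019, revised 2024.
\bibitem{AM} D. Asper\'o and M. A. Mota, \emph{Forcing consequences of PFA together with the continuum large}, Trans. Amer. Math. Soc. \textbf{367} (2015).
\bibitem{Laver} R. Laver, \emph{Making the supercompactness of $\kappa$ indestructible under $\kappa$-directed closed forcing}, Israel J. Math. \textbf{29} (1978).
\bibitem{LS} R. Laver and S. Shelah, \emph{The $\aleph_2$-Souslin hypothesis}, Trans. Amer. Math. Soc. \textbf{264} (1981).
\bibitem{MV} R. Mohammadpour and B. Veli\v ckovi\'c, \emph{Guessing models and the approachability ideal}, J. Math. Log. \textbf{21} (2021).
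\bibitem{Neeman} I. Neeman, \emph{Forcing with sequences of models of two types}, Notre Dame J. Form. Log. \textbf{55} (2014).
\bibitem{RT} D. Raghavan and S. Todor\v cevi\'c, \emph{Suslin trees, the bounding number, and partition relations}, arXiv:1602.07901.
\bibitem{Shelah} S. Shelah, \emph{Proper and improper forcing}, second ed., Springer, 1998.
\bibitem{T83} S. Todor\v cevi\'c, \emph{Forcing positive partition relations}, Trans. Amer. Math. Soc. \textbf{280} (1983), 703--720.
\bibitem{T00} S. Todor\v cevi\'c, \emph{A dichotomy for P-ideals of countable sets}, Fund. Math. \textbf{166} (2000).
\bibitem{Viale} M. Viale, \emph{A family of covering properties}, Math. Res. Lett. \textbf{15} (2008).
\end{thebibliography}
\end{document}
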